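\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}
\newtheorem{problem}[definition]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\im}{\mathrm{im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tU}{\tilde\Upsilon}

\begin{document}
\title{\bf Baxter operators and Bethe equations for\\ the generalized $q$-Onsager algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The alternating central extension of the $q$-Onsager algebra was devised as a tool for finding the spectrum of the open XXZ spin chain. Every simple Lie algebra $\mathfrak g$ has a generalized $q$-Onsager algebra, and with it a family of open spin chains with nondiagonal boundary conditions. We construct Baxter $Q$-operators for all of these chains, and express every transfer matrix in terms of them. We show that after division by an explicit scalar series, each $Q$-operator is meromorphic, with a denominator that depends on one boundary and not on the chain. We obtain Bethe equations for its zeros. These results are open-chain versions of theorems of Frenkel--Hernandez and Feigin--Jimbo--Miwa--Mukhin. As in those theorems, the twist is a formal parameter.
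\end{abstract}

\section{Introduction}

The $q$-Onsager algebra $O_q$ has generators $W_0,W_1$ subject to the $q$-Dolan/Grady relations
\[
[W_i,[W_i,[W_i,W_j]_q]_{q^{-1}}]=(q^2-q^{-2})^2[W_j,W_i]\qquad (i\ne j),
\]
where $[X,Y]_q=qXY-q^{-1}YX$. It arose in the theory of association schemes and tridiagonal pairs \cite{qSerre}, and independently in the theory of integrable systems with boundary \cite{Bas}. Its alternating central extension $\mathcal O_q$ \cite{BK05,BS} is generated by four commutative families $\mathcal W_{-k}$, $\mathcal W_{k+1}$, $\mathcal G_{k+1}$, $\tilde{\mathcal G}_{k+1}$. Terwilliger proved that $\mathcal O_q$ is the tensor product of $O_q$ and a polynomial algebra \cite{pbw}. In \cite{compact} he found a compact presentation of $\mathcal O_q$, and asked about the common eigenvectors of each family. Behind this question lies the one for which $\mathcal O_q$ was invented. Linear combinations of the four families give the conserved quantities of the open XXZ chain with arbitrary boundary fields \cite{BKxxz}, and one wants their spectrum.

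\medskip\noindent
The same problem exists for every simple Lie algebra $\mathfrak g$. The quantum loop algebra $U$ of $\mathfrak g$ has a coideal subalgebra $O$, called the generalized $q$-Onsager algebra \cite{BB,Kolb}. Sklyanin's construction \cite{Skl}, in the universal form due to Appel and Vlaar \cite{AVtr}, attaches to each finite-dimensional $U$-module $V$ a transfer matrix $t_V(z)$ with coefficients in $O$. These coefficients mutually commute.

\medskip\noindent
For closed chains the spectrum has a uniform description. Frenkel and Hernandez \cite{FH} proved a conjecture of Frenkel and Reshetikhin \cite{FR99}, which states that the eigenvalues are obtained by substituting certain polynomials into $q$-characters. The Bethe equations for the roots of these polynomials were proved in \cite{FJMM}. For open chains the known results are more special. For $\mathfrak{sl}_2$ with general boundaries there are the off-diagonal Bethe ansatz \cite{CYSW}, separation of variables \cite{KMN}, and a $Q$-operator \cite{LP}. For $\mathfrak{sl}_2$ with diagonal boundaries, $Q$-operators are constructed in \cite{VW,Tsu}. For $\mathfrak{gl}_n$ there is a separation of variables \cite{MN}. For recent work on K-operators and boundary $q$-characters see \cite{LBG,BG,Prz,ALPV}. To our knowledge, no analog of \cite{FH,FJMM} has been established for the generalized $q$-Onsager algebras. In this paper we establish one, for every $\mathfrak g$.

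\medskip\noindent
We now state the results; full definitions are in Sections 2--5. Assume that $q\in\C$ is transcendental and $0<|q|<1$. Let $\{\alpha_i\}_{i\in I_0}$ and $\{\omega_i\}_{i\in I_0}$ denote the simple roots and fundamental weights of $\mathfrak g$, and write $b_{ij}=(\alpha_i,\alpha_j)$, $q_i=q^{b_{ii}/2}$. The two boundaries are algebra homomorphisms $\chi,\chi':O\to\C$. The twist $g$ acts on a vector of weight $\mu$ as $g^\mu$. Here $u_i=g^{-\alpha_i}$ is an arbitrary nonzero multiple of an indeterminate $u$. Let $\K$ denote the quasi K-matrix of $O$, and let $\tU$ denote the dual K-matrix for $\chi'$. For a module $V$ in the category $\mathcal C$ of Hernandez and Jimbo \cite{HJ}, define
\begin{equation}\label{eq:t}
t_V(z)=\tr_{V(z)}\bigl(g\,\tU\,g\,\K^{-1}\bigr)\in O[[z]]((u^{1/2})).
\end{equation}
For the positive prefundamental module $L_i$, define $Q_i(z)=t_{L_i}(z)/t_{L_i}(0)$.

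\begin{theorem}\label{thm:1}
The map $V\mapsto t_V(z)$ induces a ring homomorphism on the Grothendieck ring of $\mathcal C$. The coefficients of all the $t_V(z)$ mutually commute. If $V$ is a finite-dimensional $U$-module, then $t_V(z)$ is obtained from the $q$-character of $V$ by the substitution
\[
Y_{i,a}\mapsto g^{2\omega_i}\,\frac{Q_i(zaq_i^{-1})}{Q_i(zaq_i)}.
\]
\end{theorem}

\noindent
By a \emph{chain} we mean an $O$-module $M=\C_\chi\otimes M_1\otimes\cdots\otimes M_\ell$, where each $M_k$ is a finite-dimensional irreducible $U$-module. No condition is placed on the spectral parameters of the $M_k$. Let $\psi^{\rm top}_{i,k}(z)$ and $\psi^{\rm bot}_{i,k}(z)$ denote the rational functions that give the eigenvalues of the $i$th Cartan current on the highest and lowest weight vectors of $M_k$. Let $n_i$ denote the coefficient of $\alpha_i$ in the sum over $k$ of the highest minus the lowest weight of $M_k$. Define the rational function
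\begin{equation}\label{eq:rho}
\rho_i(z)=\frac{(1-z^2)^2\,\theta_{\chi,i}(z)\,\theta_{\chi',i}(z)}{(1-q_i^2z^2)(1-q_i^{-2}z^2)}
\prod_{k=1}^\ell\frac{\psi^{\rm top}_{i,k}(z)\,\psi^{\rm bot}_{i,k}(z^{-1})}{\psi^{\rm top}_{i,k}(0)\,\psi^{\rm bot}_{i,k}(\infty)}.
\end{equation}
The rational function $\theta_{\chi,i}$ is given in Lemma \ref{lem:theta}; it equals $1$ if $\chi$ is the counit.

\begin{theorem}\label{thm:2}
For $i\in I_0$ there exists a polynomial $d_i(z)$ with constant term $1$, depending on $\chi'$ but not on $M$, with the following properties. Let $D_i(z)=\prod_{k\ge0}d_i(q_i^{2k}z)$, and let $F_i(z)$ denote the scalar series \eqref{eq:F}. Then for every chain $M$:
\begin{enumerate}
\item[\rm (i)] $D_i(z)Q_i(z)/F_i(z)$ acts on $M$ as a power series in $u$ whose coefficients are entire functions of $z$;
\item[\rm (ii)] at $u=0$, each eigenvalue of $Q_i(z)/F_i(z)$ on $M$ is a polynomial of degree $n_i$;
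\item[\rm (iii)] $\prod_{j\in I_0}F_j(zq^{b_{ij}})/F_j(zq^{-b_{ij}})=\rho_i(z)$.
\end{enumerate}
\end{theorem}

\noindent
Pick a common eigenvector in $M$ for the transfer matrices, over the field of Puiseux series in $u$. Let $\Q_i(z)$ denote the corresponding eigenvalue of $Q_i(z)/F_i(z)$. A \emph{Bethe root of color $i$} is a Puiseux series $w$ in nonnegative powers of $u$ at which $D_i\Q_i$ vanishes. By Theorem \ref{thm:2} and Weierstrass preparation, $n_i$ of these roots issue from the zeros of the polynomial in (ii), and the others issue from the zeros of $D_i$.

\begin{theorem}\label{thm:3}
Every Bethe root $w$ of color $i$ that is not constant in $u$ satisfies
\[
\prod_{j:\,b_{ij}\ne0}\Q_j(wq^{-b_{ij}})=-u_i^2\,\rho_i(w)\prod_{j:\,b_{ij}\ne0}\Q_j(wq^{b_{ij}}).
\]
\end{theorem}

\noindent
Theorem \ref{thm:2}(i) takes the place of polynomiality. It says that the sites of the chain contribute no poles. The poles coming from the boundary do occur; see Example \ref{ex:pole}. For finite-dimensional $V$ the series $t_V(z)$ is a Laurent polynomial in $u^{1/2}$, so the theorems describe its eigenvalues for a generic twist. We do not claim that the $d_i$ are minimal, or that the Bethe equations characterize the spectrum, and we make no assertion about constant roots.

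\medskip\noindent
The use of prefundamental modules and the argument in Section 6 follow \cite{FH,FJMM}. The identities in Section 3 are forms of the star product of Kolb and Yakimov \cite{KY} and of the coproduct identities in \cite{AVten}. The new difficulty is that the two boundaries cannot both be polynomial on $L_i$. We control the second one by showing that its matrix entries satisfy finite linear systems of $q$-difference equations.

\medskip\noindent
Here is the plan. Section 2 collects background. In Sections 3, 4 we study $\K$. In Section 5 we prove Theorem \ref{thm:1}. Sections 6, 7 treat the two boundaries. In Section 8 we prove Theorems \ref{thm:2}, \ref{thm:3}. In Section 9 we apply the results to $\mathcal O_q$, and Section 10 lists some problems.

\section{Preliminaries}

We assume $q$ transcendental so that results stated over $\mathbb Q(q)$ may be quoted. Short roots have $(\alpha,\alpha)=2$. Let $I=\{0\}\cup I_0$ index the untwisted affine diagram, and let $\delta$ denote the null root. Each element $\nu$ of the affine root lattice is uniquely $\bar\nu+m\delta$, with $\bar\nu$ in the root lattice of $\mathfrak g$. We call $m$ the \emph{degree} of $\nu$, and we let $\hgt\nu$ denote the height of $\bar\nu$. Thus $\hgt\delta=0$, and heights may be negative.

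The algebra $U$ has generators $E_i,F_i,K_i^{\pm1}$ $(i\in I)$ and the Drinfeld--Jimbo relations, along with $K_\delta=1$. (Chevalley generators never carry an argument, so $F_i$ and the series $F_i(z)$ will not be confused.) The coproduct is
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.
\]
All $U$-modules are of type 1. Let $U^+$ (resp.\ $U^-$) be generated by the $E_i$ (resp.\ $F_i$). The weight of a homogeneous element $x$ is denoted $|x|$.

We recall some facts from \cite[Chapters 1, 3]{Lus}. Give $U^+\otimes U^+$ the \emph{twisted} product $(a\otimes b)(c\otimes d)=q^{(|b|,|c|)}ac\otimes bd$. There is a coassociative algebra homomorphism $r:U^+\to U^+\otimes U^+$ with $r(E_i)=E_i\otimes1+1\otimes E_i$. We write $r(x)=\sum x_1\otimes x_2$. Then
\begin{equation}\label{eq:Dr}
\Delta(x)=\sum x_1K_{|x_2|}\otimes x_2.
\end{equation}
There is a nondegenerate symmetric form on $U^+$ with $(E_i,E_j)=\delta_{ij}(1-q_i^{-2})^{-1}$ and $(x,yy')=\sum(x_1,y)(x_2,y')$. Define $\partial_i,\partial_i'$ so that the components of $r(x)$ with first (resp.\ second) factor of weight $\alpha_i$ are $E_i\otimes\partial_ix$ (resp.\ $\partial_i'x\otimes E_i$). Then
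\begin{equation}\label{eq:comm}
xF_i-F_ix=\frac{\partial_i'(x)K_i-K_i^{-1}\partial_i(x)}{q_i-q_i^{-1}}.
\end{equation}
Let $\sigma$ denote the antiautomorphism of $U^+$ that fixes each $E_i$. It preserves the form. Let $\kappa$ denote the character of the affine root lattice with $\kappa(\alpha_i)=-q_i$ for $i\in I$. Abbreviate
\[
\kappa_x=\kappa(|x|),\qquad \zeta_x=q^{(|x|,|x|)/2}.
\]
Define algebra homomorphisms $\varphi_\pm:U^+\to U$ by $\varphi_+(E_i)=q_iK_i^{-1}E_i$ and $\varphi_-(E_i)=-q_iF_i$. Note that $\varphi_+(x)=\zeta_xK_{-|x|}x$.

\begin{lemma}\label{lem:S}
If $x\in U^+$ has nonzero weight, then $\sum\kappa_{x_2}^{-1}\zeta_{x_2}\,x_1\sigma(x_2)=0$.
\end{lemma}
\begin{proof}
We may take $x=yE_i$. Then $r(x)=\sum\bigl(y_1\otimes y_2E_i+q^{(|y_2|,\alpha_i)}y_1E_i\otimes y_2\bigr)$. The two terms contribute opposite multiples of $y_1E_i\sigma(y_2)$.
\end{proof}

\noindent
Let $R=\sum_x x\otimes x^*$, where $x$ runs through a homogeneous basis of $U^+$ and $x^*$ through the dual basis. Infinite sums of this kind are multiplied weight by weight. Pairing the second factor with an element of $U^+$ and using Lemma \ref{lem:S}, we find that for the ordinary product
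\begin{equation}\label{eq:Rinv}
R^{-1}=\sum_x\kappa_x^{-1}\zeta_x\,\sigma(x)\otimes x^*.
\end{equation}

Let $x^\pm_{i,k}$ and $\phi_i^\pm(z)=K_i^{\pm1}\exp\bigl(\sum_{m\ge1}p_{i,\pm m}z^{\pm m}\bigr)$ denote the Drinfeld generators, in the conventions of \cite{Beck,HJ}. For $m\ge1$ we have $p_{i,m}\in U^+$ and $\varphi_-(p_{i,m})=p_{i,-m}$. The matrix
\[
C_{ij}(m)=\frac{q^{mb_{ij}}-q^{-mb_{ij}}}{m}\qquad(i,j\in I_0)
\]
is invertible. For any family $\{a_i\}_{i\in I_0}$ attached to $m$ or $-m$, define $a_i^\vee$ by $\sum_jC_{ij}(m)a_j^\vee=a_i$. The Drinfeld relations give
\begin{equation}\label{eq:px}
[p^\vee_{i,m},x^\pm_{j,k}]=\pm\delta_{ij}x^\pm_{j,k+m},\qquad
[p^\vee_{i,-m},x^\pm_{j,k}]=\mp\delta_{ij}x^\pm_{j,k-m}.
\end{equation}

\begin{lemma}\label{lem:pbw}
{\rm (See \cite{Beck,Beck2,Dam}, \cite[Chapter 40]{Lus}.)}
Let $U_>$ (resp.\ $U_<$) denote the subalgebra of $U^+$ spanned by the ordered monomials in the real root vectors of positive (resp.\ negative) height. Let $U_\im$ denote the polynomial algebra on the $p_{i,m}$ with $m\ge1$.
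\begin{enumerate}
\item[\rm (i)] Multiplication $U_>\otimes U_\im\otimes U_<\to U^+$ is a bijection that preserves the form. Also $U^+=U_<U_\im U_>$ and $[p_{i,m},U_<]\subseteq U_<$.
\item[\rm (ii)] $r(U_>)\subseteq U^+\otimes U_>$ and $r(U_<)\subseteq U_<\otimes U^+$. Moreover $r(p_{i,m})-p_{i,m}\otimes1-1\otimes p_{i,m}$ is a sum of terms whose first factor has negative height.
\item[\rm (iii)] $(p_{i,m},p_{j,m})=C_{ij}(m)$.
\item[\rm (iv)] The root vectors in $U_>$ (resp.\ $U_<$) are obtained from finitely many noncommutative polynomials in the $x^+_{j,k}$ (resp.\ $K_j^{-1}x^-_{j,k}$) by raising all the indices $k$ by a common amount.
\end{enumerate}
\end{lemma}

\noindent
Let $\mathcal C$ denote the category of modules for the Borel subalgebra $\langle E_i,K_i^{\pm1}\rangle$ that have integral weights, finite-dimensional weight spaces, and weights bounded above \cite{HJ}. For a module $V$, let $V(z)$ denote $V$ with each element of degree $m$ acting as $z^m$ times its original action. An \emph{$\ell$-weight} is a joint eigenvalue $\Psi=(\Psi_j(z))_{j\in I_0}$ of the $\phi^+_j(z)$. The simple module of highest $\ell$-weight $\Psi$ is denoted $L(\Psi)$. It is called \emph{polynomial} whenever each $\Psi_j$ is a polynomial with constant term $1$. Let $\Psi_{i,a}$ have $i$th entry $1-az$ and other entries $1$, and define $L_i=L(\Psi_{i,1})$. Let $[\mu]$ denote the one-dimensional module of weight $\mu$. Write
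\[
Y_{i,a}=[\omega_i]\,\frac{\Psi_{i,aq_i^{-1}}}{\Psi_{i,aq_i}},\qquad
A_{i,a}=[\alpha_i]\prod_j\frac{\Psi_{j,aq^{-b_{ij}}}}{\Psi_{j,aq^{b_{ij}}}},\qquad V_{i,a}=L(Y_{i,a}).
\]

\begin{lemma}\label{lem:O}
\begin{enumerate}
\item[\rm (i)] {\rm \cite{HJ}} The $q$-character is an injective ring homomorphism on the Grothendieck ring of $\mathcal C$. The module $L(\Psi\Psi')$ is a subquotient of $L(\Psi)\otimes L(\Psi')$. Finite-dimensional irreducible $U$-modules are irreducible over either Borel subalgebra.
\item[\rm (ii)] {\rm \cite[Theorem 4.1]{FH}} The $q$-character of a polynomial module $L(\Psi)$ is $\Psi$ times its ordinary character.
\item[\rm (iii)] {\rm \cite{HL,FJMM}} Let $\Psi=\Psi_{i,1}^{-1}\prod_{j:\,b_{ij}\ne0}\Psi_{j,q^{-b_{ij}}}$ and $N_i=L(\Psi)$. The $q$-character of $N_i$ is $\Psi(1+A_{i,1}^{-1})$ times an ordinary character with highest term $1$.
\item[\rm (iv)] {\rm \cite{FM}} Each $\ell$-weight of a finite-dimensional irreducible $U$-module is the highest one times a product of $A_{j,a}^{-1}$, and is the lowest one times a product of $A_{j,a}$.
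\end{enumerate}
\end{lemma}

\noindent
We will meet operators on $N\otimes V$, with $N$ finite-dimensional and $V\in\mathcal C$, whose \emph{blocks} between the weight spaces of $V$ are matrices over $\C[[z]]$. Such an operator is called \emph{essentially polynomial} (resp.\ \emph{essentially entire}) whenever a single series $s(z)\in1+z\C[[z]]$ has the property that every block divided by $s(z)$ is polynomial (resp.\ entire). We call $s(z)$ a \emph{scalar factor}. The \emph{top entry} of an operator on $L(\Psi)$ is its diagonal entry at the highest weight vector.

\section{The algebra $O$ and its K-matrix}

\begin{definition}\rm
(See \cite{BB,Kolb}.) The \emph{generalized $q$-Onsager algebra} $O$ is the subalgebra of $U$ generated by
\[
B_i=q_i(K_i^{-1}E_i-F_i)\qquad(i\in I).
\]
\end{definition}
\noindent We have
\[
\Delta(B_i)=1\otimes\varphi_-(E_i)+B_i\otimes K_i^{-1}+1\otimes\varphi_+(E_i),
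\]
so $\Delta(O)\subseteq O\otimes U$. Define $\bar\Delta(B_i)=B_i\otimes K_i+1\otimes q_i(E_iK_i-F_i)$.

\begin{lemma}\label{lem:K}
{\rm (See \cite{BW,KY,AVten}.)} There exists a unique $\K\in\prod_\nu O\otimes U^+_\nu$ with weight zero term $1\otimes1$ such that $\Delta(B_i)\K=\K\bar\Delta(B_i)$ for $i\in I$.
\end{lemma}

\noindent
Use \eqref{eq:comm} and compare the coefficients of $K_i^{\pm1}$. With $X_i=(1-q_i^{-2})(B_i\otimes1+q_i\otimes E_i)$, the equation for $\K$ becomes
\begin{equation}\label{eq:dK}
(\id\otimes\partial_i)\K=X_i\K,\qquad(\id\otimes\partial_i')\K=\K X_i.
\end{equation}
Define $\flat:U^+\to O$ by $\K=(\flat\otimes\id)R$. Pair \eqref{eq:dK} with $x\in U^+$ to get
\begin{equation}\label{eq:rec}
B_i\flat(x)=\flat(E_ix)+c_i\flat(\partial_ix),\qquad
\flat(x)B_i=\flat(xE_i)+c_i\flat(\partial_i'x),
\end{equation}
where $c_i=-q_i/(1-q_i^{-2})$.

\begin{lemma}\label{lem:wick}
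For $x,y\in U^+$ we have $\flat(xy)=\sum\zeta_{x_2}(x_2,y_1)\,\flat(x_1)\flat(y_2)$.
\end{lemma}
\begin{proof}
We use induction on the length of a word $y$. Replace $y$ by $yE_i$ on the right. By \eqref{eq:rec} and induction, the terms $y_1\otimes y_2E_i$ of $r(yE_i)$ contribute $\flat(xy)B_i-c_i\flat(x\partial_i'y)$. For the terms $q^{(|y_2|,\alpha_i)}y_1E_i\otimes y_2$, note that $(x_2,y_1E_i)=(1-q_i^{-2})^{-1}(\partial_i'x_2,y_1)$. When this is nonzero, $\zeta_{x_2}=q_iq^{(\alpha_i,|y_1|)}\zeta_{\partial'_ix_2}$. So these terms contribute $-c_iq^{(\alpha_i,|y|)}\flat(\partial_i'(x)y)$. The total is $\flat(xy)B_i-c_i\flat(\partial_i'(xy))=\flat(xyE_i)$.
\end{proof}

\begin{lemma}\label{lem:rK}
Let $\Omega$ multiply $U^+_\mu\otimes U^+_\nu$ by $q^{(\mu,\nu)}$. With the ordinary product in $O\otimes U^+\otimes U^+$,
\begin{align}
(\id\otimes r)\K&=\sum_x\zeta_x\,\K_{12}\,(1\otimes x\otimes x^*)\,\K_{13},\label{eq:rK}\\
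(\id\otimes r)\K^{-1}&=(\id\otimes\Omega)\sum_y\kappa_y^{-1}\,\K_{13}^{-1}\,(1\otimes\sigma(y)\otimes y^*)\,\K_{12}^{-1}.\label{eq:rKi}
\end{align}
\end{lemma}
\begin{proof}
Equation \eqref{eq:rK} is the dual of Lemma \ref{lem:wick}, and it reads the same for the twisted product. By Lemma \ref{lem:S}, the twisted inverse of $\sum\zeta_x\,x\otimes x^*$ is $\sum\kappa_y^{-1}\zeta_y^2\,\sigma(y)\otimes y^*$. Invert \eqref{eq:rK} in the twisted algebra. In passing back to the ordinary product, the powers of $q$ combine with $\zeta_y^2$ to give $\Omega$.
\end{proof}

\begin{lemma}\label{lem:coact}
For $x\in U^+$, write $(r\otimes\id)r(x)=\sum x_1\otimes x_2\otimes x_3$. Then
\begin{equation}\label{eq:coact}
\Delta(\flat(x))=\sum\flat(x_2)\otimes\varphi_-(x_1)K_{-|x_2|}\varphi_+(x_3).
\end{equation}
Equivalently, with $R^\pm=(\varphi_\pm\otimes\id)R$,
\begin{equation}\label{eq:RKR}
(\Delta\otimes\id)\K=R^-_{23}\Bigl(\sum_x\flat(x)\otimes K_{-|x|}\otimes x^*\Bigr)R^+_{23}.
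\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma(x)$ denote the right side of \eqref{eq:coact}. By \eqref{eq:rec} it suffices to show that $\Delta(B_i)\Gamma(x)=\Gamma(E_ix)+c_i\Gamma(\partial_ix)$. For $y\in U^+$, induction on a word $y$ gives
\begin{align*}
\varphi_+(E_i)\varphi_-(y)={}&q^{(\alpha_i,|y|)}\varphi_-(y)\varphi_+(E_i)+c_i\varphi_-(\partial_iy)\\
&-c_iq^{(\alpha_i,|y|-\alpha_i)}\varphi_-(\partial_i'y)K_i^{-2}.
\end{align*}
Multiply $\Gamma(x)$ by the three summands of $\Delta(B_i)$, using \eqref{eq:rec} for the second and the above identity for the third. The terms in which $E_i$ is attached to $x_1$, $x_2$ or $x_3$ sum to $\Gamma(E_ix)$. The term involving $\partial_ix_1$ is $c_i\Gamma(\partial_ix)$. The terms involving $\partial_ix_2$ and $\partial_i'x_1$ cancel, since coassociativity gives $\sum x_1\otimes\partial_ix_2\otimes x_3=\sum\partial_i'x_1\otimes x_2\otimes x_3$.
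\end{proof}

\begin{definition}\rm
Define $\Upsilon_\chi=(\chi\otimes\id)\K$. Let $\tU$ be obtained from $\Upsilon_{\chi'}$ by multiplying the component of weight $\nu$ by $\kappa(\nu)^{-1}$.
\end{definition}
\noindent
By \eqref{eq:dK}, the elements $\sigma(\Upsilon_\chi)$ and $\Upsilon_\chi$ satisfy the same recursion. Hence
\begin{equation}\label{eq:sig}
\sigma(\Upsilon_\chi)=\Upsilon_\chi.
\end{equation}

The argument in the next lemma is that of \cite{AVtrig}. Put $z=v^h$, where $h$ is the Coxeter number. After a diagonal change of basis, $E_i$ and $F_i$ act on $V(z)$ as $vE_i$ and $v^{-1}F_i$ for every $i\in I$.

\begin{lemma}\label{lem:schur}
Let $V$ be a finite-dimensional irreducible $U$-module, and let $O\to\mathcal A$ be an algebra homomorphism. If $X\in(\mathcal A\otimes\mathrm{End}\,V)((v))$ commutes with each $\Delta(B_i)$, then $X\in\mathcal A((v))\otimes1$ and its coefficients commute with the image of $O$. Moreover $\Upsilon_\chi^{\pm1}$ is essentially polynomial on $V(z)$.
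\end{lemma}
\begin{proof}
The highest weight line of $V$ is a generalized eigenspace for the $p_{i,-m}\in U^-$, and it generates $V$ under $U^-$. So only scalars commute with $U^-$ on $V$. The lowest coefficient of $X$ commutes with every $F_i$, so it has the form $a\otimes1$. The next order of the commutation relation says that $[B_i,a]\otimes K_i^{-1}$ is a commutator with $F_i$. Take the trace over $V$. Since $\tr K_i^{-1}\ne0$, we get $[B_i,a]=0$. Subtract the lowest term of $X$ and repeat.

Now take $\mathcal A=\C$. The equations of Lemma \ref{lem:K} for $\Upsilon_\chi$ on $V(z)$ are linear over $\C(v)$. By the above, their solution space over $\C((v))$ has dimension one. So $\Upsilon_\chi$ divided by its top entry is rational.
\end{proof}

\section{A triangular factorization}

By Lemma \ref{lem:pbw}(i) we have $R=R_>R_\im R_<$, where the factors are the canonical elements of the three subalgebras. By Lemma \ref{lem:pbw}(ii),(iii), the form on $U_\im$ is a Hopf pairing for which the $p_{i,m}$ are primitive. Therefore
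\begin{equation}\label{eq:Rim}
R_\im=\exp\Bigl(\sum_{i,m}p^\vee_{i,m}\otimes p_{i,m}\Bigr).
\end{equation}
Here and below $i\in I_0$ and $m\ge1$. Define $P_{i,m}=\flat(p_{i,m})$. A factorization of $\K$ of the following kind was anticipated in \cite{ALPV}. We need an explicit form only for the middle factor.

\begin{proposition}\label{prop:gauss}
The $P_{i,m}$ mutually commute. We have $\K=\K_>\K_\im\K_<$, where $\K_>=(\flat\otimes\id)R_>$, $\K_<=(\flat\otimes\id)R_<$, and
\[
\K_\im=\exp\Bigl(\sum_{i,m}P^\vee_{i,m}\otimes p_{i,m}+\tfrac12\otimes p^\vee_{i,m}p_{i,m}\Bigr).
\]
\end{proposition}
\begin{proof}
Let $x\in U_>$, $f\in U_\im$, $y\in U_<$. Apply Lemma \ref{lem:wick} to $x\cdot fy$ and to $f\cdot y$. By Lemma \ref{lem:pbw}(ii), the two elements being paired have different heights unless both are scalars. So $\flat(xfy)=\flat(x)\flat(f)\flat(y)$, which gives the factorization with middle factor $(\flat\otimes\id)R_\im$.

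Apply Lemma \ref{lem:wick} to $p_{i,m}\cdot f$. Only terms of height zero survive, and we get
\[
\flat(p_{i,m}f)=P_{i,m}\flat(f)+\sum_jC_{ij}(m)\,\flat(\partial f/\partial p_{j,m}).
\]
Taking $f=p_{j,n}$ shows that the $P_{i,m}$ commute. For commuting variables $a_{i,m}$, the same equation is a system of differential equations whose solution is
\[
\flat\Bigl(\exp\sum a_{i,m}p_{i,m}\Bigr)=\exp\Bigl(\sum a_{i,m}P_{i,m}+\tfrac12\sum C_{ij}(m)a_{i,m}a_{j,m}\Bigr).
\]
Now set $a_{i,m}=1\otimes p_{i,m}^\vee$.
\end{proof}

\noindent
Applying $\chi$, we write $\Upsilon_\chi=\Upsilon_>\Upsilon_\im\Upsilon_<$. On a vector of $V(z)$ on which each $p_{i,m}$ has eigenvalue $\pi_{i,m}z^m$, the eigenvalue of $\Upsilon_\im$ is
\begin{equation}\label{eq:eig}
\exp\sum_{i,m}\bigl(\chi(P^\vee_{i,m})\pi_{i,m}z^m+\tfrac12\pi^\vee_{i,m}\pi_{i,m}z^{2m}\bigr).
\end{equation}

\begin{lemma}\label{lem:top}
Let $\pi_{i,m}$ denote the eigenvalue of $p_{i,m}$ on the highest weight vector of $L=L(\Psi)$. The top entry of $\tU$ on $L(z)$ is
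\[
\exp\sum_{i,m}\bigl(-\chi'(P^\vee_{i,m})\pi_{i,m}z^m+\tfrac12\pi^\vee_{i,m}\pi_{i,m}z^{2m}\bigr).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:sig} we have $\Upsilon_{\chi'}=\sigma(\Upsilon_<)\sigma(\Upsilon_\im)\sigma(\Upsilon_>)$. So its top entry is the eigenvalue of $\sigma(\Upsilon_\im)$ on the highest weight vector. Apply Lemma \ref{lem:S} with $x=p_{i,m}$ to this vector. The terms in which $x_2$ has positive height vanish. Hence $\sigma(p_{i,m})$ has eigenvalue $-\kappa(m\delta)\pi_{i,m}$. Passing to $\tU$ removes the factor $\kappa(m\delta)$.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $k(z)$ denote the $2\times2$ corner of $\Upsilon_\chi^{-1}$ on $V_{i,q_i^{-1}}(z)$ for the weights $\omega_i$, $\omega_i-\alpha_i$. Let $k_{00}$ denote its top entry. Then $\theta_{\chi,i}=\det k/k_{00}^2$ is rational, and
\[
\exp\sum_m\chi(P_{i,m})z^m=\frac{(1-z^2)\,\theta_{\chi,i}(z)}{\sqrt{(1-q_i^2z^2)(1-q_i^{-2}z^2)}}.
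\]
If $\chi$ is the counit then $\theta_{\chi,i}=1$.
\end{lemma}
\begin{proof}
Rationality follows from Lemma \ref{lem:schur}. Since $\Upsilon_\chi^{-1}=\Upsilon_<^{-1}\Upsilon_\im^{-1}\Upsilon_>^{-1}$, the function $\theta_{\chi,i}$ is the eigenvalue of $\Upsilon_\im$ on the first weight space divided by that on the second. On the first, $\pi_{j,m}=\delta_{ij}(1-q_i^{-2m})/m$. The second $\ell$-weight is the first times $A_{i,1}^{-1}$, which lowers $\pi^\vee_{j,m}$ by $\delta_{ij}$. By \eqref{eq:eig},
\[
\log\theta_{\chi,i}=\sum_m\chi(P_{i,m})z^m-\sum_m\frac{(q_i^m-q_i^{-m})^2}{2m}z^{2m}.
\]
This is the stated formula.

For the counit, \eqref{eq:rec} shows that $\Upsilon_\chi$ involves only weights divisible by $2$. No $\pm\alpha_i+m\delta$ is divisible by $2$, so $k$ is diagonal. The two weights form a complete $\alpha_i$-string. So the equation of Lemma \ref{lem:K} for $B_i$ restricts to the corner, and it forces the diagonal entries to be equal.
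\end{proof}

\section{The transfer matrices}

Fix a character $\xi$ of the weight lattice, and put $g^\mu=\xi(\mu)u^{-\hgt\mu}$. In detail, \eqref{eq:t} means
\begin{equation}\label{eq:t2}
t_V(z)=\sum_{\mu,\nu}g^{\mu+\nu}\,\tr\bigl(\tU_{\mu\nu}(z)\,(\K^{-1})_{\nu\mu}(z)\bigr),
\end{equation}
where the subscripts indicate blocks on $V(z)$. Each power of $u$ involves finitely many pairs $\mu,\nu$. At $z=0$ both matrices are unitriangular, so $t_V(0)=\sum_\mu g^{2\mu}\dim V_\mu$. Also $t_{[\mu]}(z)=g^{2\mu}$ and $t_{V(a)}(z)=t_V(az)$.

\begin{proposition}\label{prop:mult}
For $V,V'\in\mathcal C$ we have $t_{V\otimes V'}(z)=t_{V'}(z)t_V(z)$.
\end{proposition}
\begin{proof}
Consider the term of \eqref{eq:t2} in which $\K^{-1}$ carries $V_\mu\otimes V'_{\mu'}$ to $V_\nu\otimes V'_{\nu'}$ and $\tU$ carries it back. The Cartan elements in \eqref{eq:Dr} contribute
\[
q^{(\nu'-\mu',\mu)+(\mu'-\nu',\nu)}=q^{-(\nu-\mu,\nu'-\mu')}.
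\]
This cancels $\Omega$ in \eqref{eq:rKi}. By \eqref{eq:rK} we have $r(\tU)=\sum_x\zeta_x\kappa_x^{-2}\,\tU x\otimes x^*\tU$. Therefore
\[
t_{V\otimes V'}=\sum_{x,y}\zeta_x\kappa_x^{-2}\kappa_y^{-1}\,
\tr_{V'}\bigl(g\,x^*\tU g\,\K^{-1}y^*\bigr)\,
\tr_V\bigl(g\,\tU x\,g\,\sigma(y)\K^{-1}\bigr).
\]
In the trace over $V$, move $\sigma(y)$ to the left of the adjacent $g$. In the trace over $V'$, move $y^*$ cyclically to the front and then past $g$. The resulting factors $g^{|y|}$ and $g^{-|y|}$ cancel.

These rearrangements involve only finite sums. Indeed, once the powers of $u$ and $z$ are fixed, the weights at which $g$ acts lie in a finite set, and so do the weights of the elements of $U^+$ that stand between the $g$'s. It remains to show that
\[
\sum_{x,y}\zeta_x\kappa_x^{-2}\kappa_y^{-1}\,x\sigma(y)\otimes y^*x^*=1\otimes1.
\]
Pair the second factor with $a\in U^+$. The result is $\kappa_a^{-1}\sum\kappa_{a_2}^{-1}\zeta_{a_2}\,a_2\sigma(a_1)$. If $a$ has nonzero weight, this is zero by the $\sigma$-image of Lemma \ref{lem:S}.
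\end{proof}

\noindent{\it Proof of Theorem \ref{thm:1}.}
By \eqref{eq:t2}, the series $t_V(z)$ depends only on the multiplicities of the simple subquotients of $V$. Proposition \ref{prop:mult} now gives the first assertion. The Grothendieck ring is commutative by Lemma \ref{lem:O}(i). So $t_V(z)$ commutes with $t_{V'}(az)$ for every $a\in\C^\times$, which gives the second assertion.

By Lemma \ref{lem:O}(ii), the class of $L_i(a)$ divided by its ordinary character has $q$-character $\Psi_{i,a}$. Our homomorphism sends this quotient to $Q_i(az)$. The third assertion follows from the injectivity in Lemma \ref{lem:O}(i), as in \cite[Theorem 4.8]{FH}. \hfill$\Box$

\medskip\noindent
In the same way, Lemma \ref{lem:O}(iii) gives $c(u)\in1+u\C[[u]]$ such that
\begin{equation}\label{eq:NQ}
t_{N_i}(z)Q_i(z)=c(u)\Bigl(\prod_{j:\,b_{ij}\ne0}Q_j(zq^{-b_{ij}})+u_i^2\prod_{j:\,b_{ij}\ne0}Q_j(zq^{b_{ij}})\Bigr).
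\end{equation}

\section{The first boundary}

In this section $L=L(\Psi)$ is a polynomial module, and $\pi_{j,m}$ is the eigenvalue of $p_{j,m}$ on its highest weight vector. For $L=L_i$ we have $\pi_{j,m}=-\delta_{ij}/m$. The following lemma is essentially contained in \cite{FH,FJMM}; we include a proof.

\begin{lemma}\label{lem:poly}
Fix weights $\mu,\nu$ of $L$.
\begin{enumerate}
\item[\rm (i)] Every element of $U_>$ or $U_<$ of sufficiently large degree has zero block from $L_\mu$ to $L_\nu$.
\item[\rm (ii)] On $L_\mu$ the operator $p_{j,m}-\pi_{j,m}$ is nilpotent, and it is zero for $m$ sufficiently large.
\end{enumerate}
\end{lemma}
\begin{proof}
The nilpotency in (ii) is Lemma \ref{lem:O}(ii). Thus $\mathrm{ad}\,p_{j,1}$ is nilpotent on the space of linear maps between any two weight spaces. It raises the index of $x^\pm_{j,k}$ by one, up to a nonzero scalar. So $x^\pm_{j,k}$ vanishes on a given weight space for large $k$. By Lemma \ref{lem:pbw}(iv), the same holds for all real root vectors of large degree.

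An ordered monomial from $L_\mu$ to $L_\nu$ has at most $|\hgt(\mu-\nu)|$ factors, and these act on finitely many weight spaces. If its degree is large, then some factor has large degree. This gives (i).

Let $l$ denote the highest weight vector. Then $L=U_<l$, and $(p_{j,m}-\pi_{j,m})yl=[p_{j,m},y]l$ for $y\in U_<$. The element $[p_{j,m},y]\in U_<$ has degree at least $m$. Now (i) gives the rest of (ii).
\end{proof}

\noindent Define
\[
T_i^\pm(z)=\exp\sum_mp^\vee_{i,\pm m}z^m/m.
\]
For a finite-dimensional irreducible $U$-module $N$, let $f^+_{i,N}(z)$ denote the eigenvalue of $T_i^+(z)$ on the highest weight vector. Let $f^-_{i,N}(z)$ denote the eigenvalue of $T_i^-(z)$ on the lowest weight vector.

\begin{lemma}\label{lem:R}
On $N\otimes L(z)$ the operators $R^{\pm1}$ and $(R^\pm)^{-1}$ are essentially polynomial. For $L=L_i$, the operator $(R^\pm)^{-1}$ has scalar factor $f^\pm_{i,N}(z)$.
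\end{lemma}
\begin{proof}
By \eqref{eq:px}, conjugation by $T_i^+(z)$ sends $x^-_{j,k}\mapsto x^-_{j,k}-\delta_{ij}zx^-_{j,k+1}$. The $x^-_{j,k}$ generate $N$ from its highest weight vector, so $T_i^+(z)/f^+_{i,N}(z)$ is polynomial on $N$. Conjugation by $T_i^-(z)$ and by $T_i^+(z)^{-1}$ sends $x^+_{j,k}$ to $x^+_{j,k}-\delta_{ij}zx^+_{j,k-1}$ and $x^+_{j,k}-\delta_{ij}zx^+_{j,k+1}$, respectively. Starting from the lowest weight vector, we find that $T_i^-(z)/f^-_{i,N}(z)$ is polynomial on $N$, and that $T_i^+(z)^{-1}$ is essentially polynomial on $N$.

By Lemma \ref{lem:poly}(i), the factors $R_>^{\pm1}$, $R_<^{\pm1}$ have polynomial blocks. In \eqref{eq:Rim}, split the second tensor factor as $\pi_{j,m}+(p_{j,m}-\pi_{j,m})$. By Lemma \ref{lem:poly}(ii), the second part contributes a polynomial on each weight space. The first part contributes one factor $T_j^+(az)^{-1}$ to $R_\im$ for each factor $\Psi_{j,a}$ of $\Psi$.

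The same statements hold after applying $\varphi_\pm$ to the first tensor factor, with $T_j^\pm$ in place of $T_j^+$. Since $N$ is finite-dimensional, the products of blocks involve only finite sums.
\end{proof}

\begin{proposition}\label{prop:first}
For a chain $M$, the operator $\K^{-1}$ is essentially polynomial on $M\otimes L(z)$. For $L=L_i$ it has scalar factor
\[
\exp\Bigl(\sum_m\chi(P^\vee_{i,m})\frac{z^m}{m}-\tfrac12\sum_{j,m}\pi^\vee_{j,m}\pi_{j,m}z^{2m}\Bigr)\prod_{k=1}^\ell f^+_{i,M_k}(z)f^-_{i,M_k}(z).
\]
\end{proposition}
\begin{proof}
First let $\ell=0$. In $\Upsilon_\chi^{-1}=\Upsilon_<^{-1}\Upsilon_\im^{-1}\Upsilon_>^{-1}$ the raising operator acts first. The weights of $L$ are bounded above, so each block is a finite sum of products of blocks. By Lemma \ref{lem:poly}, the outer factors have polynomial blocks, and $\Upsilon_\im^{-1}$ is polynomial on each weight space after multiplication by \eqref{eq:eig}.

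For $\ell\ge1$, invert \eqref{eq:RKR} with $M_\ell$ in the second position. The middle factor is a conjugate of $\K_{13}$ by the operator that acts as $q^{-(\mu,\nu)}$ on $(M_\ell)_\mu\otimes L_\nu$. So the blocks of its inverse are constant multiples of the blocks of $\K^{-1}$ for the shorter chain. Now use induction and Lemma \ref{lem:R}. The sums are finite because $M_\ell$ is finite-dimensional.
\end{proof}

\section{The second boundary}

The argument of Proposition \ref{prop:first} does not apply to $\Upsilon_{\chi'}$. There the lowering operator acts first, and each block is an infinite sum. We use a functional equation instead.

\begin{proposition}\label{prop:second}
For a polynomial module $L$, the operator $\tU$ is essentially entire on $L(z)$. For $L=L_i$ there is a polynomial $d_i$ with constant term $1$ such that $D_i(z)=\prod_{k\ge0}d_i(q_i^{2k}z)$ is a common denominator for the entries of $\tU$ divided by its top entry.
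\end{proposition}
\begin{proof}
The blocks of $\tU$ on $L(z)$ are constant multiples of the blocks of $\Upsilon=\Upsilon_{\chi'}$ on $L(z/\kappa(\delta))$. So it suffices to treat $\Upsilon$.

Write $L=L(\Psi)$. Choose a positive power $\eta$ of $q$ and a finite-dimensional irreducible $U$-module $V$ whose highest $\ell$-weight is $\Psi(z)/\Psi(\eta z)$, up to a constant weight. Any common positive power of the $q_j^2$ will do. For $L=L_i$ take $\eta=q_i^2$ and $V=V_{i,q_i}$. By Lemma \ref{lem:O}(i), the $U^+$-module $L$ is a subquotient of $V\otimes L(\eta)$, and the highest weight vectors correspond.

The \emph{depth} of a weight is the height of its difference from the highest weight. An entry of $\Upsilon$ on $L(z)$ from depth $a$ to depth $a'$ is a constant linear combination of entries of $\Upsilon$ on $V(z)\otimes L(\eta z)$ between the same depths. By \eqref{eq:Dr} and \eqref{eq:rK}, the latter are constant linear combinations of products of entries of the three factors in
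\begin{equation}\label{eq:three}
\bigl(\Upsilon|_{V(z)}\otimes1\bigr)\;R|_{V(z)\otimes L(\eta z)}\;\bigl(1\otimes\Upsilon|_{L(\eta z)}\bigr).
\end{equation}
The first factor is essentially polynomial by Lemma \ref{lem:schur}. The second equals $R$ on $V\otimes L(\eta z^2)$, so it is essentially polynomial by Lemma \ref{lem:R}. Let $s(z)$ denote the product of their scalar factors.

We determine which entries of the third factor occur. Suppose that we start at depths $\gamma$ in $V$ and $\beta$ in $L$, so $a=\gamma+\beta$. Suppose that the third factor carries depth $\beta$ to depth $\beta'$. Then $R$ changes both depths by the same integer $e$, and $e\ge-\gamma$. The final depth in $L$ is $\beta'+e\le a'$. Hence
\[
\beta+\beta'\le\beta+a'+\gamma=a+a'.
\]
Thus for each $n$, the finitely many entries whose two depths sum to at most $n$ form a closed system.

Let $S(z)\in1+z\C[[z]]$ solve $S(z)=s(z)S(\eta z)$. Let $X(z)$ denote the vector of the above entries divided by $S(z)$. We have shown that
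\[
X(z)=\Pi(z)X(\eta z)
\]
for a square matrix $\Pi(z)=\sum_{j=0}^J\Pi_jz^j$. Write $X=\sum X_mz^m$. Then
\[
(1-\eta^m\Pi_0)X_m=\sum_{j=1}^J\eta^{m-j}\Pi_jX_{m-j}.
\]
Since $|\eta|<1$, for large $m$ the norm of $X_m$ is at most a constant times $|\eta|^m\max_{1\le j\le J}\|X_{m-j}\|$. So $X$ is entire. The series $S$ does not depend on $n$, so $\Upsilon$ is essentially entire.

For $n=0$ the system is a single equation $X(z)=d(z)X(\eta z)$. Here $d(z)$ is the product of the top entries of the two polynomial matrices obtained from \eqref{eq:three}, and $d(0)=1$. So the top entry of $\Upsilon/S$ is $\prod_{k\ge0}d(\eta^kz)$. For $L=L_i$, take $d_i(z)=d(z/\kappa(\delta))$.
\end{proof}

\section{The spectrum}

For a chain $M$, define
\begin{equation}\label{eq:F}
F_i(z)=\exp\Bigl(\sum_m\bigl(\chi(P^\vee_{i,m})+\chi'(P^\vee_{i,m})\bigr)\frac{z^m}{m}\Bigr)\prod_{k=1}^\ell f^+_{i,M_k}(z)f^-_{i,M_k}(z).
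\end{equation}

\noindent{\it Proof of Theorem \ref{thm:2}.}
(i) Multiply the scalar factor in Proposition \ref{prop:first} by the top entry in Lemma \ref{lem:top}, for $L=L_i$. The quadratic terms cancel and the product is $F_i(z)$. By \eqref{eq:t2} and Propositions \ref{prop:first}, \ref{prop:second}, each coefficient of $u$ in $D_it_{L_i}/F_i$ is a finite sum of products of polynomials and entire functions. Finally, $t_{L_i}(0)\in1+u\C[[u]]$.

\smallskip\noindent
(ii) At $u=0$ only the top entries contribute to \eqref{eq:t2}. By Proposition \ref{prop:gauss} and Lemma \ref{lem:top},
\[
Q_i(z)|_{u=0}=\exp\sum_m\bigl(P^\vee_{i,m}+\chi'(P^\vee_{i,m})\bigr)z^m/m.
\]
By \eqref{eq:coact} and Lemma \ref{lem:pbw}(ii), the element $\Delta(P_{i,m})$ equals $P_{i,m}\otimes1+1\otimes(p_{i,m}+p_{i,-m})$ plus terms whose second factor has positive height; compare \cite{Prz}. So the $P_{i,m}$ act on $M$ in a block triangular way. The eigenvalues of $Q_i/F_i$ at $u=0$ are therefore products over $k$ of eigenvalues of
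\[
T_i^+(z)T_i^-(z)\big/f^+_{i,M_k}(z)f^-_{i,M_k}(z)
\]
on $M_k$. Take an $\ell$-weight of $M_k$, and write it in the two ways given by Lemma \ref{lem:O}(iv). Each factor $A_{i,a}^{-1}$ in the first expression contributes $1-az$. Each factor $A_{i,a}$ in the second contributes $1-z/a$. The factors with $j\ne i$ contribute $1$. The total degree is $n_i$.

\smallskip\noindent
(iii) We have $\sum_jC_{ij}(m)P^\vee_{j,m}=P_{i,m}$, and similarly for $p_{i,\pm m}$. So the boundary $\chi$ contributes $\exp\sum_m\chi(P_{i,m})z^m$ to the product, and likewise for $\chi'$. These series are given in Lemma \ref{lem:theta}. The site $M_k$ contributes the eigenvalue of $K_i^{-1}\phi_i^+(z)$ on its highest weight vector, times the eigenvalue of $K_i\phi_i^-(z^{-1})$ on its lowest weight vector. The result is \eqref{eq:rho}. \hfill$\Box$

\begin{lemma}\label{lem:N}
For a chain $M$, there is a series $s(z)\in1+z\C[[z]]$ such that $t_{N_i}(z)/s(z)$ acts on $M$ as a power series in $u$ with entire coefficients.
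\end{lemma}
\begin{proof}
As a $U^+$-module, $N_i$ is a subquotient of $V\otimes L$. Here $V=V_{i,q_i^{-1}}$, and $L$ is the polynomial module of highest $\ell$-weight $\prod_{j\ne i,\,b_{ij}\ne0}\Psi_{j,q^{-b_{ij}}}$. By \eqref{eq:t2}, it suffices to show that $\tU$ and $\K^{-1}$ are essentially entire on $(V\otimes L)(z)$ and $M\otimes(V\otimes L)(z)$, respectively.

For $\tU$ this follows from \eqref{eq:rK}, Lemmas \ref{lem:schur}, \ref{lem:R}, and Proposition \ref{prop:second}.

For $\K^{-1}$ we use \eqref{eq:rKi}. Its first factor is essentially polynomial by Proposition \ref{prop:first}. Its middle factor is essentially polynomial by \eqref{eq:Rinv} and Lemma \ref{lem:R}. Its last factor is $\K^{-1}$ on $M\otimes V(z)$, which we expand using \eqref{eq:RKR}. The operator $R^-$ on $M_k\otimes V(z)$ is the quasi R-matrix. The operator $R^+$ is the quasi R-matrix for the twist of $M_k$ by the automorphism $E_j\mapsto-F_jK_j$, $F_j\mapsto-K_j^{-1}E_j$, $K_j\mapsto K_j^{-1}$. On finite-dimensional irreducible modules the R-matrix is a scalar series times a rational matrix \cite{FR92}. With Lemma \ref{lem:schur}, this shows that the last factor is essentially polynomial. All the sums are finite because $V$ is finite-dimensional.
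\end{proof}

\noindent{\it Proof of Theorem \ref{thm:3}.}
Let $\mathcal E$ denote the ring of entire functions. Scale the eigenvector so that its coordinates lie in $\C[[u^{1/n}]]$ and one of them is $1$. Then an eigenvalue is a $\C[[u^{1/n}]]$-linear combination of matrix entries. So $D_j\Q_j$ lies in $\mathcal E[[u^{1/n}]]$, and so does the eigenvalue $\tau$ of $t_{N_i}/s$ from Lemma \ref{lem:N}.

Divide \eqref{eq:NQ} by $\prod_jF_j(zq^{-b_{ij}})$ and use Theorem \ref{thm:2}(iii). We obtain
\[
H(z)\,\tau(z)\,\Q_i(z)=c(u)\Bigl(\prod_j\Q_j(zq^{-b_{ij}})+u_i^2\rho_i(z)\prod_j\Q_j(zq^{b_{ij}})\Bigr).
\]
The products are over the $j$ with $b_{ij}\ne0$, and $H\in\C[[z]]$ does not involve $u$. At $u=0$ the right side is a nonzero polynomial, by Theorem \ref{thm:2}(ii). Hence $H$ is a ratio of entire functions.

Multiply the equation by a nonzero entire function, independent of $u$, that clears the denominators of $H$, $\rho_i$ and the $\Q_j$. The result is an identity in $\mathcal E[[u^{1/n}]]$, which we may evaluate at $w$. A nonzero entire function does not vanish at a nonconstant Puiseux series, so the multiplier may be cancelled again. The left side vanishes at $w$, and $c(u)\ne0$. \hfill$\Box$

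\section{The alternating generators revisited}

Now let $\mathfrak g=\mathfrak{sl}_2$. Then $O=O_q$, with $W_j=q^{-1/2}(q-q^{-1})B_j$ for $j=0,1$ \cite{Kolb}. The scalars $s_j=\chi(W_j)$ and $s'_j=\chi'(W_j)$ are arbitrary. We regard $O_q$ as a subalgebra of $\mathcal O_q$. We use the conventions of \cite[Section~4]{compact}, and write
\begin{align*}
\mathcal W^-(t)&=\sum_{k\in\N}\mathcal W_{-k}t^k,&\mathcal W^+(t)&=\sum_{k\in\N}\mathcal W_{k+1}t^k,\\
\mathcal G(t)&=\sum_{k\in\N}\mathcal G_kt^k,&\tilde{\mathcal G}(t)&=\sum_{k\in\N}\tilde{\mathcal G}_kt^k.
\end{align*}
Let $V=V_{1,q^{-1}}$ and put $z=-v^2$. In a suitable basis of $V(z)$, the generators $E_1,E_0$ act as $q^{1/2}ve_{12}$, $q^{1/2}ve_{21}$. The generators $F_1,F_0$ act as $q^{-1/2}v^{-1}e_{21}$, $q^{-1/2}v^{-1}e_{12}$. Solving the equations of Lemma \ref{lem:K}, we find that $\Upsilon_\chi$ is a scalar multiple of
\begin{equation}\label{eq:22}
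\begin{pmatrix}1-z^2&v(s_1+s_0z)\\ v(s_0+s_1z)&1-z^2\end{pmatrix}.
\end{equation}

\begin{proposition}\label{prop:alt}
Let $t=(q+q^{-1})/(q^{-1}z+qz^{-1})$. Up to an invertible central series, $t_V(z)$ is equal to
\begin{equation}\label{eq:I}
u_1^{-1}\tilde{\mathcal G}(t)+u_1\mathcal G(t)+(q^2-q^{-2})\,t\,\bigl(s_1'\mathcal W^-(t)+s_0'\mathcal W^+(t)\bigr).
\end{equation}
\end{proposition}
\begin{proof}
Let $e=-(q^2-q^{-2})t$, and consider the following form of the K-operator from \cite{BS}:
\[
X=\begin{pmatrix}\tilde{\mathcal G}(t)&e\bigl(qv^{-1}\mathcal W^+(t)+q^{-1}v\mathcal W^-(t)\bigr)\\
e\bigl(qv^{-1}\mathcal W^-(t)+q^{-1}v\mathcal W^+(t)\bigr)&\mathcal G(t)\end{pmatrix}.
\]
The four entries of the equation $\bar\Delta(B_1)X=X\Delta(B_1)$ follow from the defining relations
\begin{align*}
&[W_1,\tilde{\mathcal G}(t)]_q=[\mathcal G(t),W_1]_q=-(q^2-q^{-2})^2\bigl(\mathcal W^+(t)-t\mathcal W^-(t)\bigr),\\
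&[W_1,\mathcal W^+(t)]=0,\qquad (q+q^{-1})\,t\,[\mathcal W^-(t),W_1]=\tilde{\mathcal G}(t)-\mathcal G(t).
\end{align*}
The equation for $B_0$ follows by symmetry. So $\K X$ commutes with each $\Delta(B_j)$. By Lemma \ref{lem:schur}, the matrix $X$ is $\K^{-1}$ times a series that commutes with $W_0,W_1$. This series is central by \cite{pbw}, and its constant term is the nonzero scalar $\tilde{\mathcal G}_0$.

The matrix $\tU$ is proportional to \eqref{eq:22} with $s_j$ replaced by $s_j'$ and $v$ replaced by $-q^{-1}v$. Computing $\tr(g\tU gX)$ gives a scalar multiple of \eqref{eq:I}.
\end{proof}

\noindent
The series \eqref{eq:I} generates the conserved quantities of Baseilhac and Koizumi \cite{BKxxz}. So our theorems describe the joint eigenvalues of these linear combinations of the alternating generators. Theorem \ref{thm:1} becomes
\begin{equation}\label{eq:TQ}
t_V(z)Q_1(z)=u_1^{-1}Q_1(q^{-2}z)+u_1Q_1(q^2z).
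\end{equation}
Write $s_j=\lambda_j+\lambda_j^{-1}$ and $s'_j=\lambda'_j+\lambda_j'^{-1}$. By Lemma \ref{lem:theta} and \eqref{eq:22},
\[
\theta_{\chi,1}(z)=(1-z^2)^{-2}\prod_{\epsilon,\epsilon'=\pm1}\bigl(1+\lambda_0^\epsilon\lambda_1^{\epsilon'}z\bigr).
\]
For the XXZ chain with sites $M_k=V_{1,a_k/q}$ we have $n_1=\ell$, and the Bethe equations are
\begin{align*}
\frac{\Q_1(q^{-2}w)}{\Q_1(q^2w)}=-u_1^2\,
&\frac{\prod_{\epsilon,\epsilon'}(1+\lambda_0^\epsilon\lambda_1^{\epsilon'}w)(1+\lambda_0'^{\,\epsilon}\lambda_1'^{\,\epsilon'}w)}{(1-w^2)^2(1-q^2w^2)(1-q^{-2}w^2)}\\
&\times\prod_{k=1}^\ell\frac{(1-q^{-2}a_kw)(1-q^{-2}w/a_k)}{(1-a_kw)(1-w/a_k)}.
\end{align*}
In this rank, closely related descriptions of the spectrum are known \cite{LP,KMN,CYSW}.

\begin{example}\label{ex:pole}\rm
Let $\chi=\chi'$ be the counit, and let $\ell=0$. By \eqref{eq:22}, both K-matrices are scalars on $V(z)$. So \eqref{eq:TQ} becomes
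\[
(1+u_1^2)\Q_1(z)=\Q_1(q^{-2}z)+u_1^2\rho_1(z)\Q_1(q^2z).
\]
Using $\Q_1(0)=1$ we obtain
\[
\Q_1(z)=1+u_1^2\,\frac{q-q^{-1}}{q+q^{-1}}\,\frac{q^2z^2}{1-q^2z^2}+O(u_1^4).
\]
Thus the denominator $D_1$ cannot be omitted from Theorem \ref{thm:2}.
\end{example}

\section{Problems for further study}

\begin{problem}\rm
Find the minimal polynomials $d_i$. Describe the principal parts of $\Q_i$ at the zeros of $D_i$, and decide whether this description and Theorem \ref{thm:2} characterize the spectrum.
\end{problem}

\begin{problem}\rm
Show that the series in Theorem \ref{thm:2}(i) converges for all sufficiently small complex $u$, uniformly on compact sets of $z$.
\end{problem}

\begin{problem}\rm
The family $\{\mathcal W_{-k}\}_{k\in\N}$ arises from \eqref{eq:I} in the limit $s_1'\to\infty$. Find the corresponding limit of the $Q$-operator, and use it to study the common eigenvectors asked for in \cite[Section~13]{compact}.
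\end{problem}

\end{document}
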